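\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}[thm]{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\Gn}{\mathbb G_n}\newcommand{\Sn}{\mathbb S_n}\newcommand{\WW}{\mathbb W}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cI}{\mathcal I}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}\newcommand{\fu}{\mathfrak u}\newcommand{\eps}{\varepsilon}
\newcommand{\pic}{\mathfrak{pic}}\newcommand{\Disp}{\mathrm{Disp}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\std}{\mathrm{std}}
\newcommand{\ext}{{\textstyle\bigwedge}}
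\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\conv}{conv}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Tot}{Tot}\DeclareMathOperator{\map}{Map}

\title[The sharp algebraicity range for Picard groups]{The sharp algebraicity range for Picard groups in $K(n)$-local homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine when the $K(n)$-local Picard group is algebraic at heights $2\le n\le p-2$. The exotic Picard group $\kappa_n$ vanishes if and only if $(n-1)^2<2p-2$, and we find its order when $p\ge 3n/2$. The input is a computation of the first rows of the descent spectral sequence, carried out on the stack of displays. The same computation proves the chromatic vanishing conjecture for all $p>n+1$.
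\end{abstract}
\maketitle
\tableofcontents

An invertible $K(n)$-local spectrum has an algebraic invariant, namely its Morava $E$-theory with the action of the stabilizer group $\Gn$. The invertible spectra that this invariant cannot distinguish from the sphere form the \emph{exotic Picard group} $\kappa_n$. At odd primes, Barthel--Schlank--Stapleton--Weinstein \cite{BSSW} determined the quotient $\Pic_{K(n)}/\kappa_n$, so $\kappa_n$ is the part of Hopkins' Picard group that remains to be understood.

Li--Zhang \cite{LZ} and Mor \cite{Mor} identified the $E_2$-page of the profinite descent spectral sequence for $\Pic_{K(n)}$. From it, Li--Zhang deduce an algebraicity theorem for $E_n^{hG}$, with a bound given by the cohomological dimension of the closed subgroup $G$. In the principal case $G=\Gn$, it is the bound of Hopkins--Mahowald--Sadofsky \cite{HMS}:
\[
\kappa_n=0\quad\text{if }(p-1)\nmid n\text{ and } n^2<2p-1 .
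\]
Culver--Zhang \cite{CZ} asked whether $\kappa_n$ also vanishes when $n^2=2p-1$, and obtained conditional results, for instance at $(n,p)=(3,5)$. In the other direction, exotic elements are known at $n=p-1$ \cite{GHMR,BGHS}. We know of no earlier example with $(p-1)\nmid n$.

Our first main result replaces this bound by the optimal one. Let $N_m$ be the number of subsets of $\{1,3,\dots,2n-3\}$ with sum $2m(p-1)$.

\begin{thm*}[Main Theorem \ref{thm:pic}]
Let $2\le n\le p-2$.
\begin{enumerate}
\item $\kappa_n=0$ if and only if $(n-1)^2<2p-2$.
\item $\kappa_n$ surjects onto $(\Z/p)^{N_1}$.
\item If $n^2\le 2(p-1)(p-n+1)$, for instance if $p\ge 3n/2$, then $\kappa_n$ has order $p^{N_1+N_2+\cdots}$.
\end{enumerate}
\end{thm*}

This answers the question of Culver--Zhang. The first new vanishing cases are $(n,p)=(3,5)$, $(4,7)$, $(5,11)$, $(5,13)$ and $(6,17)$. On the other side, $\kappa_5\cong\Z/7$ at $p=7$ and $\kappa_6\cong\Z/11$ at $p=11$. For $p\ge7$, exotic elements first appear at height $\lceil 1+\sqrt{2p-2}\,\rceil$.

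To go beyond the cohomological dimension, one has to compute the rows of the spectral sequence. This is our second main result.

\begin{thm*}[Main Theorem \ref{thm:coh}]
Let $2\le n\le p-2$.
\begin{enumerate}
\item The map $H^*_c(\Gn;W(\F_{p^n}))\to H^*_c(\Gn;\pi_0E_n)$ is an isomorphism.
\item For $1\le m\le p-n$, the group $H^*_c(\Gn;\pi_{2m(p-1)}E_n)$ equals $\alpha_m\cdot H_c^*(\Gn;\Z_p)$. It is an $\F_p$-vector space with Poincar\'e series $\mathsf t\prod_{i=1}^{n-1}(1+\mathsf t^{2i-1})$.
\end{enumerate}
\end{thm*}

Part (1) is the chromatic vanishing conjecture \cite[Conjecture 1.1.4]{BGH} for $p>n+1$. As far as we know, it had been proved only at heights $n\le2$. Kang--Salch \cite{KS} and Dotto--Le Hung \cite{DL} computed the cohomology with \emph{constant} coefficients. With Lubin--Tate coefficients, degreewise finiteness at all heights is proved in \cite{OA}, which does not compute the groups.

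The proof has three steps. As in \cite{CZ}, we first dualize, which gives local cohomology at the closed point of Lubin--Tate space. In Section \ref{sec:disp} we show that this is the \emph{global} cohomology of a line bundle on the stack of displays, because the strata of lower height contribute nothing. In Section \ref{sec:fil} we degenerate that stack, in the spirit of Lazard \cite{Laz}. In Section \ref{sec:comp} we compute the degenerate stack on the flag variety. Section \ref{sec:pic} then returns to Picard groups.

Several ideas come from earlier work. The height strata and their automorphism groups are used, through perfectoid geometry, in \cite{BMR,OA}, and \cite{BMR} also removes a term by the action of roots of unity. The algebra $H^*(B;\ext\fb)$ and its role in Lazard's theory are due to Dotto--Le Hung \cite{DL}. Filtering $\cO(G)$ under Frobenius-twisted conjugation is a technique of Bendel--Nakano--Pillen \cite{BNP}. A $J$-homomorphism is used to construct invertible spectra in \cite{BBGHPS}.

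We treat only $G=\Gn$, and our method does not reach heights $n\ge p-1$; see Question \ref{q}.

\subsection*{Notation and conventions}
\begin{itemize}
\item Throughout, $2\le n\le p-2$, $k=\F_{p^n}$, $\WW=W(k)$, and $\Gn=\Sn\rtimes\mathrm{Gal}(k/\F_p)$. Cohomology of profinite groups is continuous.
\item $A=\pi_0E_n/p=k[[u_1,\dots,u_{n-1}]]$ has maximal ideal $\fm$, and $\omega^j=\pi_{2j}E_n/p$. The class $\alpha_m\in H^1(\Gn;\pi_{2m(p-1)}E_n)$ is the Bockstein of $v_1^m$.
\item $W$ is the Witt ring scheme over $k$, with Frobenius $F$, Verschiebung $V$ and Teichm\"uller map $[-]$. These act on matrices entrywise. We write $z_r$ for Witt components, $x^{ab}$ for matrix entries, and $\bar x$ for reduction modulo $V$.
\item $W[F]=\ker F$ is Cartier dual to $\widehat{\mathbb G}_a$. Hence $H^*(W[F];k)$ is exterior on the class of $z_0$.
\item $G=\GL_n$ over $k$, with diagonal torus $T$, characters $\eps_1,\dots,\eps_n$, and upper triangular Borel subgroup $B=TU$. We write $B'=TU'$ for the Borel subgroup of the order $n\prec1\prec\dots\prec n-1$, and $\fb'\supset\fn'$ for the Lie algebras of $B'$ and $U'$. We put $L=\GL_{n-1}\times\mathbb G_m$.
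\item \emph{Change of rings} refers to the following fact \cite{Ho}. Given a flat affine groupoid over $X$ and an affine $X'\to X$, suppose that the scheme of arrows starting in $X'$ is faithfully flat over $X$. Then restriction to $X'$ preserves the cohomology of all comodules.
\end{itemize}

\section{Displays and the cohomology of Lubin--Tate space}\label{sec:disp}

In this section, we express $H^*(\Sn;\omega^j)$ as the dual of the cohomology of a line bundle on the stack of displays.

\subsection{Recollections on displays}
Let $Y=\GL_n(W)$, and let $\cP\subset Y$ be the subgroup defined by $x^{nb}\in VW$ for $b<n$. Define a homomorphism $\sigma\colon\cP\to Y$ by
\[
\sigma(x)^{nb}=V^{-1}x^{nb},\qquad \sigma(x)^{bn}=pFx^{bn}\qquad(b<n),
\]
and by $\sigma(x)^{ab}=Fx^{ab}$ for the other entries. The group $\cP$ acts on $Y$ by $x\cdot y=xy\sigma(x)^{-1}$.

The quotient stack $\Disp$ classifies displays of height $n$ and dimension $1$, not necessarily nilpotent \cite{Zi}. The display of $y$ has $P=W^n$ and $\Fil P=\langle e_1,\dots,e_{n-1}\rangle+VWe_n$, with operators $\Phi_1e_b=ye_b$ for $b<n$ and $\Phi e_n=ye_n$. Nilpotent displays are equivalent to formal $p$-divisible groups, with Lie algebra $P/\Fil P$ \cite{Zi,Lau}. Over an algebraically closed field, all displays correspond to $p$-divisible groups.

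A character $\chi$ of $L$ is a character of $\cP$, and we put
\[
H^*(\Disp;\chi)=H^*(\cP;\cO(Y)\otimes\chi).
\]
Its $0$-cocycles are the functions with $f(x\cdot y)=\chi(x)f(y)$. The line bundle $\omega$ corresponds to $-\eps_n$. We set
\[
K=\sum_{b<n}(\eps_b-\eps_n),\qquad \chi_j=K+j\eps_n .
\]
The Kodaira--Spencer isomorphism identifies the tangent bundle of $A$ with $\Hom(\Fil P/VP,\,P/\Fil P)$. So $\chi_j$ restricts to $\Omega^{n-1}_A\otimes\omega^{-j}$.

For $g=\bar y$, put $w_0=e_n$ and $w_{i+1}=g\cdot w_i^{(p)}$. Let $v_i$ be the last coordinate of $w_i$, and let $I_h=(v_1,\dots,v_{h-1})\subset\cO(Y)$. Let $Y_h$ be the locus where $I_h$ vanishes and $v_h$ is invertible. It contains the permutation matrix $y_h$ of the cycle $e_n\mapsto e_1\mapsto\dots\mapsto e_{h-1}\mapsto e_n$.

\begin{lem}\label{lem:strata}
The sequence $v_1,\dots,v_n$ is regular and generates the unit ideal. Modulo $I_h$, the function $v_h$ is an invariant section of $\omega^{p^h-1}$. The orbit map $\cP\to Y_h$ of $y_h$ is faithfully flat.
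\end{lem}
\begin{proof}
At a point where $I_h$ vanishes, the vectors $w_0,\dots,w_{h-1}$ are linearly independent. Indeed, applying the inverse of $w\mapsto gw^{(p)}$ to a relation eventually gives one that involves $w_0$, the only one of these vectors with nonzero last coordinate. Since $dv_i=\sum_b(w_{i-1}^b)^p\,dg^{nb}$, the differentials $dv_1,\dots,dv_h$ are independent there. Since $n+1$ vectors cannot be independent, $v_1,\dots,v_n$ have no common zero.

Let $x\in\cP$ and $t=\bar x^{nn}$. By induction on $h$, modulo $I_h$ the element $x$ replaces $w_h$ by $t^{-p^h}\bar x(w_h+w)$, where $w$ is a combination of $w_1,\dots,w_{h-1}$. So it multiplies $v_h$ by $t^{1-p^h}$.

Over $\bar k$ there are exactly $n$ isomorphism classes of $p$-divisible groups of height $n$ and dimension $1$. So each $Y_h(\bar k)$ is one orbit. Truncating Witt vectors writes $\cP\to Y_h$ as a limit of orbit maps of smooth algebraic groups acting transitively on smooth varieties. These maps are faithfully flat, and hence so is their limit.
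\end{proof}

\subsection{Vanishing on the strata of lower height}

\begin{lem}\label{lem:van}
For $h<n$ and all $j\in\Z$, we have $H^*(\cP;\cO(Y_h)\otimes\chi_j)=0$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:strata} and change of rings, this is the cohomology of the stabilizer of $y_h$ with coefficients in $\chi_j$. The display of $y_h$ is $P^c\oplus P^{et}$, where $P^c$ has basis $e_n,e_1,\dots,e_{h-1}$ and $P^{et}$ is a sum of $f=n-h$ \'etale displays of rank one.

A map from $P^c$ to one of these summands is determined by the image $z$ of $e_n$. It satisfies $z=pF^hz$, so it is zero. A map in the other direction is a fixed vector of $\Phi_1$. Such a vector has the form
\[
V(z)e_n+\sum_{i<h}F^{i-1}(z)e_i,\qquad z\in J:=\ker(F^{h-1}-V).
\]
So the stabilizer has the normal subgroup $J^f\rtimes\GL_f(\Z_p)$, on which $\chi_j$ is the determinant modulo $p$. It suffices to show that this subgroup has no cohomology.

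The group $J$ is trivial if $h=1$. Otherwise, giving $z_r$ weight $p^r$ degenerates $J$ to $\ker F^{h-1}$, which is an iterated extension of $h-1$ copies of $W[F]$. Let $T_f(\F_p)\subset\GL_f(\Z_p)$ be the Teichm\"uller torus. As a $T_f(\F_p)$-module, $H^*(J^f;k)$ is therefore a subquotient of $\ext(\std^{\oplus(h-1)})$. The weights of $H^*(J^f;k)\otimes\det$ are thus represented by integer vectors with entries in $[1,h]$.

The Iwahori subgroup of $\GL_f(\Z_p)$ has index prime to $p$. Since $p>f+1$, its pro-$p$ part is saturated $p$-valued. By Lazard's theory, the mod $p$ cohomology of that pro-$p$ group is a $T_f(\F_p)$-subquotient of $\ext\mathfrak{gl}_f^\vee$; see \cite[Ch.~V]{Laz} and \cite{DL}. The weights of $\ext\mathfrak{gl}_f^\vee$ have sum zero and entries in $[1-f,f-1]$.

A nonzero cohomology class would therefore give a vector with positive sum and entries in $[2-f,n-1]$, all divisible by $p-1$. This is impossible, since $p-1>n$.
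\end{proof}

\begin{prop}\label{prop:dual}
For all $s,j\in\Z$, there are isomorphisms
\[
H^s(\Sn;\omega^j)\cong H^{n^2+n-1-s}(\Disp;\chi_j)^\vee .
\]
They are linear over $H^*(\Disp;\cO)$, which acts on the left side through a ring map to $H^*(\Sn;A)$.
\end{prop}
\begin{proof}
Let $M_h=H^{h-1}_{I_h}(\cO(Y))$, so that $M_1=\cO(Y)$. There are exact sequences
\[
0\to M_h\to M_h[v_h^{-1}]\to M_{h+1}\to0 .
\]
By Lemma \ref{lem:strata}, the middle term has an exhaustive filtration with quotients $\cO(Y_h)\otimes\omega^i$. So Lemma \ref{lem:van} gives $H^{*+n-1}(\Disp;\chi_j)\cong H^*(\cP;M_n\otimes\chi_j)$.

The universal deformation of the Honda display $y_n$ has matrix $(1+\sum_b[u_b]E_{nb})y_n$, where $E_{nb}$ is a matrix unit \cite[\S2.2]{Zi}. On it, $v_i\equiv u_i$ modulo $(u_1,\dots,u_{i-1})$. The map
\[
\cP\times\Spec A/\fm^r\longrightarrow\Spec\cO(Y)/I_n^r
\]
is faithfully flat modulo $I_n$, and it takes a regular sequence generating $I_n$ to one generating $\fm$. By the local flatness criterion, it is faithfully flat.

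By Lubin--Tate theory and the equivalence with formal groups, the restricted groupoid on $\Spec A/\fm^r$ is the action groupoid of $\Sn$. Change of rings and a colimit over $r$ give
\[
H^*(\cP;M_n\otimes\chi_j)\cong H^*\big(\Sn;H^{n-1}_\fm(\Omega_A^{n-1}\otimes\omega^{-j})\big).
\]
By the residue pairing, the last coefficient module is the continuous dual of $\omega^j$. Finally, $\Sn$ has no $p$-torsion and its adjoint representation has trivial determinant. So it is an orientable Poincar\'e duality group of dimension $n^2$ at $p$ \cite[Ch.~V]{Laz}. All the identifications respect cup products.
\end{proof}

\section{A filtration on the stack of displays}\label{sec:fil}

In this section, we construct a convergent multiplicative spectral sequence for $H^*(\Disp;\chi)$.

\subsection{Coordinates}
Let $\cI\subset\cP$ be the group of $x$ with $\bar x\in U$. The quotient $\cP/T\cI$ is the flag variety of $L$, where $T$ is embedded by Teichm\"uller lifts. By Kempf's vanishing theorem, $H^*(\Disp;\chi)$ is the part of $H^*(\cI;\cO(Y))$ on which cochains transform under $T$ by $\chi$.

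To $x\in\cI$ we attach two matrices of Witt vectors.
\begin{itemize}
\item $\mu$ is upper unipotent, with $\mu^{ab}=x^{ab}$ for $a<b$.
\item $\beta$ is supported on the positions $a\succeq b$. We put $\beta^{an}=Fx^{an}$ for $a<n$, and $V\beta^{ab}=x^{ab}-\delta_{ab}$ in the other positions $a\succeq b$.
\end{itemize}
With $S=\sigma(x)$, we have $u:=\bar S\in U'$ and $x^{nb}=VS^{nb}$ for $b<n$. Moreover,
\begin{equation}\label{eq:rel}
\begin{gathered}
F\mu^{ab}=S^{ab}\quad(a<b<n),\qquad F\mu^{an}=\beta^{an}\quad(a<n),\\
F\beta^{ab}=V^{-1}(S^{ab}-\delta_{ab})\quad(a\succeq b).
\end{gathered}
\end{equation}

Put $\eta=1/np$. Choose $d_1<\dots<d_n$ with $d_1=0$, all consecutive gaps equal to $1+\eta$, except that $d_n-d_{n-1}=2+\eta$. Set
\[
\ell=d_n-d_1,\qquad D=\frac{p\ell}{p-1}=\ell+\frac Dp .
\]
Since $\ell<n+1/p\le(p-1)^2/p$, we have
\begin{equation}\label{eq:D}
\ell<D<p-1 .
\end{equation}

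In a ring filtered by weights, say that a Witt vector $z$ has \emph{degree} $\le d$ if each $z_r$ has weight $\le p^rd$. By the homogeneity of the Witt polynomials, such a bound is preserved by sums, and bounds add under products. The operator $V$ divides a bound by $p$, while $F$ and $V^{-1}$ multiply it by $p$. We assign the weights
\[
\mathrm{wt}(\mu^{ab}_r)=p^r(d_b-d_a),\qquad \mathrm{wt}(\beta^{ab}_r)=p^{r+1}.
\]
A monomial in these variables is \emph{reduced} if all its exponents are less than $p$.

\begin{lem}\label{lem:free}
Let $R$ be a $k$-algebra placed in weight zero, and let $y\in Y(R)$. Let $g'\in G(R[\mu_0])$ satisfy $\mathrm{wt}(g'^{ab})\le d_n-d_a$ and $\bar y^{-1}\bar\mu g'\in U'$. Then the scheme of $x\in\cI$ with $x[g']=y\sigma(x)$ has coordinate ring $R[\mu,\beta]/\eqref{eq:rel}$. This ring is free over $R$ on the reduced monomials.
\end{lem}
\begin{proof}
Build a matrix $x$ from $\mu$ and $\beta$ as above, with last row determined by
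\[
x^{nb}=VS^{nb}\quad(b<n),\qquad S=y^{-1}x[g'].
\]
These equations determine $x$ and $S$ recursively, one Witt component at a time. The relations \eqref{eq:rel} then say exactly that $S=\sigma(x)$.

The recursion shows that $x^{ab}$ has degree $\le\max(d_b-d_a,1)$, and that $S$ has degree $\le\ell+1<p$. So each relation equates the $p$-th power of a variable with terms of lower weight, and there is one relation for each variable. Weights are positive and discrete, so the reduced monomials form a basis.
\end{proof}

Take $R=\cO(Y\times U')$ and $g'=\bar\mu^{-1}\bar yu$. The lemma then shows that change of rings applies to the Teichm\"uller map $G\to Y$. The restricted groupoid has coordinate ring
\[
\Gamma=\cO(G\times U')[\mu,\beta]/\eqref{eq:rel},\qquad g'=\bar\mu^{-1}gu,\qquad S=[g]^{-1}x[g'] .
\]
Let $C(\chi)$ be the part of its cobar complex that transforms under $T$ by $\chi$. This complex computes $H^*(\Disp;\chi)$. The characters of the coordinates under $T$ are
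\begin{equation}\label{eq:char}
g^{ab}\colon\eps_a-p\eps_b,\qquad \mu_r^{ab}\colon p^r(\eps_a-\eps_b),\qquad u^{ab}\colon p(\eps_a-\eps_b),\qquad\beta_r^{ab}\colon p^{r+1}(\eps_a-\eps_b).
\end{equation}

\subsection{The weight filtration}
We now give $u$ weight zero and grade $\cO(G)$ by $\mathrm{wt}(g^{ab})=-d_a$. Let $\Fil_d\Gamma$ be spanned by the images of the monomials of weight $\le d$. Put $\fa=\mathfrak{gl}_n/\fn'$, $\fa^\sharp=\fa\otimes W[F]$, and $U^\sharp=\ker(F\colon U(W)\to U(W))$.

\begin{prop}\label{prop:gr}
The structure maps of $\Gamma$ are filtered. The reduced monomials form a filtered basis over $\cO(G\times U')$. The associated graded groupoid is the action groupoid of
\[
U^\sharp\times(U'\ltimes\fa^\sharp)
\]
on $G$, where $U^\sharp$ acts on the left through $U$, the group $U'$ acts on the right, and $\fa^\sharp$ acts trivially.
\end{prop}
\begin{proof}
The entries of $g'=\bar\mu^{-1}gu$ are homogeneous of the same weights as those of $g$. By homogeneity, $[g]^{ab}$ has degree $\le-d_a$ and $([g]^{-1})^{ab}$ has degree $\le d_b$, and the same holds for $g'$. If $M^{ab}$ has degree $\le d$, say that it has \emph{excess} $\le d+d_a-d_b$. The entries of $[g]^{-1}M[g']$ have degree at most the largest excess in $M$.

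We claim that $S$ has degree $\le D$, by induction on Witt components. The entries of $x$ then satisfy:
\begin{equation}\label{eq:ex}
\begin{cases}
\text{excess}\le0,&a<b;\\
\text{degree}\le1,&a\ge b;\\
\text{degree}\le D/p,&a=n>b.
\end{cases}
\end{equation}
So every excess is at most $\ell+D/p=D$, which continues the induction.

By \eqref{eq:D}, the relations \eqref{eq:rel} again equate $p$-th powers with terms of lower weight. Rewriting a monomial by these relations never raises its weight, and the process terminates by the proof of Lemma \ref{lem:free}. So the reduced monomials form a filtered basis, and the relations in $\gr\Gamma$ are $F\mu=F\beta=0$.

It remains to treat the composite of two arrows $[g_0]\xleftarrow{x}[g_1]\xleftarrow{x'}[g_2]$. Clearly $u(xx')=uu'$. Write $S=[u]+V\psi$, so that $\psi$ has degree $\le pD$. By \eqref{eq:rel}, $\psi=\psi_++F\beta$ with $\psi_+$ supported on $a\prec b$. Put $S_+=[u]+V\psi_+$ and
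\[
\Theta=S_+\beta'+\beta S'_++p\beta\beta'=[u]\beta'+\beta[u']+V(\psi\psi'-\psi_+\psi_+').
\]
Then $SS'=S_+S_+'+VF\Theta$. Since $\cI$ is reduced, we may cancel $F$ in this identity, which gives the first two formulas below. The third follows by multiplying $x$ and $x'$ directly.
\begin{align*}
\beta(xx')^{ab}&=\Theta^{ab}&&(a\succeq b),\\
\mu(xx')^{ab}&=(\mu\mu')^{ab}+V\Theta^{ab}&&(a<b<n),\\
\mu(xx')^{an}&=(\mu\mu')^{an}+V(\beta\beta')^{an}&&(a<n).
\end{align*}

The key estimate is that $V(\psi\psi')$ has degree $\le D+1$. Write $x-[g_0][u][g_1]^{-1}=V\xi$. The entries of $V\xi$ satisfy \eqref{eq:ex}, and $\psi=F[g_0]^{-1}\,\xi\,F[g_1]$. Hence the middle factors cancel in the product:
\[
\psi\psi'=F[g_0]^{-1}\,\xi\xi'\,F[g_2].
\]
So the degree of $V(\psi\psi')$ is bounded by the largest sum of the excesses of $V\xi^{ab}$ and $V\xi'^{bc}$. There are three cases.
\begin{itemize}
\item If $a<b$ or $b<c$, the sum is at most $D$.
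\item If $a\ge b\ge c$, and $a<n$ or $c=n$, it is at most $d_a-d_c+2\le\ell$.
\item If $a=n>c$ and $b\ge c$, one of the two entries is an off-diagonal entry of the last row. The sum is at most $\ell+D/p+1=D+1$.
\end{itemize}

By \eqref{eq:D}, $D+1<p$. The entry $(\psi_+\psi'_+)^{ab}$ vanishes when $a\succeq b$ and when $b=a+1<n$. In these positions, $\Theta^{ab}$ is $([u]\beta'+\beta[u'])^{ab}$ plus a term of degree less than $p$. In all positions, $\Theta$ has degree $\le2p$.

Thus for $a<b<n$, the term $V\Theta^{ab}$ has degree $\le1$ if $b=a+1$, and degree $\le2$ otherwise. Also $V(\beta\beta')^{an}$ has degree $\le2$. In each case this is strictly less than $d_b-d_a$. So composition is filtered, and in the associated graded it is
\[
(\mu,u,\beta)(\mu',u',\beta')=\big(\mu\mu',\,uu',\,[u]\beta'+\beta[u']\bmod\fn'\big).
\]
Replacing $\beta$ by $\beta[u]^{-1}$ identifies this with the stated group law.

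The counit is clearly filtered. Let $\widetilde\Gamma$ be the Rees algebra, with parameter $\varpi$. The shear map $(x,x')\mapsto(x,xx')$ is a map of $\varpi$-torsion-free algebras that is an isomorphism both modulo $\varpi$ and after inverting $\varpi$. So it is an isomorphism, and inversion is filtered too.
\end{proof}

\subsection{Convergence}
The filtration is exhaustive, but it is not bounded below, because $\cO(G)$ has weights of both signs. The next proposition shows that this does no harm.

\begin{prop}\label{prop:conv}
For each $\chi$, the complex $\Fil_dC(\chi)$ is acyclic for all $d\ll0$. Hence there are convergent multiplicative spectral sequences
\[
E_1(\chi)=H^*(\gr C(\chi))\Longrightarrow H^*(\Disp;\chi),
\]
whose differentials strictly lower the weight.
\end{prop}
\begin{proof}
A $B\times B'$-equivariant $\cO(G)$-module $M$ is graded by the left action of $T$. It gives a comodule $M[\varpi]$ over the Rees groupoid $\widetilde\Gamma$, and a filtered complex $C(M;\chi)$. Each $\Fil_dC(M;\chi)$ is exact in $M$ and commutes with filtered colimits. The Cousin complex \cite{Ke} is a finite resolution of $\cO(G)$ by the local cohomology modules $M_w$ along the Bruhat cells $Z=BwB'$. So it suffices to treat each $M_w$.

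Let $U^w=wU'^{-}w^{-1}$, where $U'^-$ is opposite to $U'$. Points of the open set $U^wwTU'$ factor uniquely as $g=qwtq'$. The cell $Z$ is cut out by the entries $q^{ab}$ with $a>b$. Filter $M_w$ by the annihilators of the powers of the ideal of $Z$. Each quotient $N$ is free over $\cO(Z)$ on monomials in the inverses of these entries. We will bound $d$ independently of $N$.

Let $Z_0\subset Z$ be defined by $q'=1$. Given $g\in Z$ and $\bar\mu\in U$, there is a unique $u\in U'$ with $g'=\bar\mu^{-1}gu\in Z_0$. It is a homogeneous function of weight zero. The matrix $g'$ has the same factor $t$ as $g$, and its factor $q$ is a homogeneous polynomial function of $\bar\mu$ and of the factor $q$ of $g$. So Lemma \ref{lem:free} applies with $R=\cO(Z)$. As in Proposition \ref{prop:gr}, the ring of arrows from $Z_0$ to $Z$ then has the reduced monomials as a filtered $\cO(Z)$-basis.

The corresponding base change of $\widetilde\Gamma$ is $\varpi$-torsion-free by flatness. So it is the Rees algebra of this ring, and it is free over $\cO(Z)[\varpi]$. By change of rings, we may restrict the Rees groupoid from $Z$ to $Z_0$.

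The restricted cobar complex for $N$ has a filtered basis of monomials. Each is a product of a Laurent monomial in $t_1,\dots,t_n$ and a monomial in the variables
\[
q^{ab}\ (a<b),\qquad (q^{ab})^{-1}\ (a>b),\qquad\mu_r^{ab},\qquad\beta_r^{ab}.
\]
The function $t_b$ has weight $-d_{w(b)}$ and character $\eps_{w(b)}-p\eps_b$. Choose $z\in\mathbb R^n$ with $z_{w(b)}-pz_b=d_{w(b)}$ for all $b$. Then $\max z-\min z\le\ell/(p-1)<1$.

Add to the weight of each monomial the pairing of its character with $z$. Each $t_b$ now has weight zero. Each listed variable has character $p^i(\eps_a-\eps_b)$ and old weight at least $p^i$, for some $i\ge0$, so its new weight is positive. On monomials of character $\chi$, the old and new weights differ by $\langle\chi,z\rangle$. So the restricted complex is zero in weights $d<-\langle\chi,z\rangle$.
\end{proof}

\section{Computations of the cohomology of the stabilizer group}\label{sec:comp}

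In this section, we compute $E_1(0)$ and $E_1(\chi_{m(p-1)})$ and show that the spectral sequences collapse. We write $\Lambda_i=\Lambda_k(x_1,x_3,\dots,x_{2i-1})$, where $x_s$ has degree $s$.

\subsection{The $E_1$-page}
Let $B_L=B'\cap L$, with Lie algebra $\fb_L$. The first assertion below is essentially due to Dotto--Le Hung \cite{DL}. We recall the argument to obtain the second.

\begin{lem}\label{lem:DL}
We have $H^*(B';\ext\fb')=\Lambda_n$, with $x_{2i-1}\in H^{i-1}(B';\ext^i\fb')$. Under restriction, $H^*(B_L;\ext\fb_L)$ is free over $\Lambda_{n-1}$ on $1$ and a class $\xi\in H^0(B_L;\fb_L)$.
\end{lem}
\begin{proof}
The groups $H^j(G/B';\Omega^i)$ vanish for $i\ne j$ and are trivial $G$-modules \cite[II.6.18]{Ja}. Since $p>n$, their sum is the quotient of $k[c_1,\dots,c_n]$ by the first $n$ power sums, where the $c_a$ are the Chern roots. This ring is $H^*(B';\ext\fn')$.

Filter $\ext\fb'$ using $0\to\fn'\to\fb'\to\mathfrak t\to0$, whose extension class gives the Chern roots. Then $H^*(B';\ext\fb')$ is the homology of the Koszul complex with $d\xi_a=c_a$, where $\xi_a$ is the standard basis of $\mathfrak t$. The power sums form a regular sequence, so this homology is exterior on $x_{2i-1}=\sum_ac_a^{i-1}\xi_a$.

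The same computation applies to $L$, where $c_n=0$. It gives the exterior algebra on $\xi=\xi_n$ and the classes $\sum_{a<n}c_a^{i-1}\xi_a$ for $i<n$.
\end{proof}

\begin{prop}\label{prop:E1}
We have $E_1(0)=\Lambda_n$. For every $j$, the page $E_1(\chi_j)$ is finite in each degree. Moreover:
\begin{enumerate}
\item $E_1(\chi_0)$ is free over $\Lambda_n$ on one class of degree $n-1$.
\item For $1\le m\le p-n$, the module $E_1(\chi_{m(p-1)})$ is free over $H^*(B_L;\ext\fb_L)$ on one class of degree $3n-3$.
\end{enumerate}
In all these cases, a class coming from $\ext^i\fb'$ has weight $ip$ plus a constant.
\end{prop}
\begin{proof}
The trace form gives $H^*(\fa^\sharp;k)=\ext\fa^\vee=\ext\fb'$. Here $\ext^i\fb'$ has weight $ip$, so the Hochschild--Serre spectral sequence for $\fa^\sharp$ collapses. By Proposition \ref{prop:gr} and \eqref{eq:char},
\begin{equation}\label{eq:E1}
E_1(\chi)=\bigoplus_{\theta-p\gamma=\chi}H^*\big(B';\ \ext\fb'\otimes R\Gamma(U^\sharp;\cO(G))_\theta\otimes(-\gamma)\big).
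\end{equation}
The subscript means that cochains transform by $\theta$ under the left action of $T$.

The module $\cO(G)$ has an exhaustive filtration with quotients $H^0(\lambda^*)\boxtimes H^0(\lambda)$, one for each dominant $\lambda$ \cite[II.4.20]{Ja}. Put $r=(n-1)/2$, and let
\[
\rho=(r,r-1,\dots,-r),\qquad\rho'=(r-1,\dots,-r,r)=\rho-K
\]
be the half sums of positive roots for $B$ and $B'$. Write $\conv(\nu)$ for the convex hull of the permutations of $\nu$. If $(\lambda,\theta,\gamma)$ contributes to \eqref{eq:E1}, then
\begin{equation}\label{eq:conv}
\theta-\rho\in\conv(\lambda+\rho),\qquad\lambda+\rho\in\conv(\gamma+\rho'-\nu)
\end{equation}
for some weight $\nu$ of $\ext\fb'$. We justify the two conditions in turn.

The group $U^\sharp$ is an iterated extension of copies of $W[F]$. So its cohomology is a subquotient of the coefficient module tensored with the exterior algebra on the $\mu_0^{ab}$. Thus $\theta$ is a weight of $H^0(\lambda)$ plus a sum of distinct positive roots, which gives the first condition.

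For the second, $H^*(B';H^0(\lambda)\otimes\kappa)$ is the $\Ext$ from the Weyl module of highest weight $\lambda^*$ to $R\mathrm{Ind}_{B'}^G\kappa$. It vanishes unless a composition factor of the latter has highest weight $\ge\lambda^*$. By strong linkage, this forces $\lambda+\rho\in\conv(\rho'-\kappa)$ \cite[II.4.13--14, II.6.13]{Ja}. We apply this with $\kappa=\nu-\gamma$.

Since $\rho'-\nu\in\conv(\rho)$, the conditions \eqref{eq:conv} imply that
\begin{equation}\label{eq:max}
\text{every entry of }\theta-\rho\text{ is at most }\max\gamma+r .
\end{equation}
They also imply that $\theta$, $\lambda$ and $\gamma$ have the same sum of entries.

For $\chi=\chi_j$ we have $\theta-\rho=p\gamma-\rho'+j\eps_n$. So the sum of $\gamma$ is fixed, and \eqref{eq:max} bounds $\max\gamma$. Only finitely many triples contribute, which proves finiteness.

For $\chi=0$ we have $\theta-\rho=p\gamma-\rho$. Here $\gamma$ has sum zero, and \eqref{eq:max} gives $(p-1)\max\gamma\le n-1$. So $\gamma=\theta=0$, and then $\lambda=0$. Therefore $E_1(0)=H^*(B';\ext\fb')$.

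Now let $j=m(p-1)$ with $0\le m\le p-n$, and write $\gamma=\gamma'-m\eps_n$. Then $\gamma'$ has sum zero and
\[
\theta-\rho=p\gamma'-\rho'-m\eps_n .
\]
At an index $a$ where $\gamma$ is maximal, \eqref{eq:max} gives $(p-1)\gamma'_a\le n-1$. Hence $\max\gamma\le0$. At an arbitrary index $b$, it now gives $p\gamma'_b\le n-1+m<p$. So $\gamma'=0$.

Thus $\theta-\rho$ is a permutation of $\rho-m\eps_n$, while $\gamma+\rho'-\nu\in\conv(\rho-m\eps_n)$. By \eqref{eq:conv}, $\lambda=-m\eps_n$, so $H^0(\lambda)=\Sym^m(\std^\vee)$. The point $\theta-\rho$ is then a vertex of $\conv(\lambda)+\conv(\rho)$. So $\theta=-m\eps_n+K$ is a weight of $H^0(\lambda)$ plus a sum of distinct positive roots in exactly one way, and this way uses $n-1$ roots. The $U^\sharp$-cohomology of character $\theta$ is therefore a line in degree $n-1$. As $\Lambda_n$-modules,
\begin{equation}\label{eq:Nm}
E_1(\chi_j)\cong H^{*-(n-1)}\big(B';\ \ext\fb'\otimes\Sym^m(\std^\vee)\otimes m\eps_n\big).
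\end{equation}
This proves (1).

Let $m\ge1$. Let $Q\supset B'$ be the stabilizer of the line $ke_n$, and let $\fu$ be the Lie algebra of its unipotent radical, so that $\fb'/\fu=\fb_L$. The weights $\nu$ of $\ext^i\fu\otimes\ext\fb_L$ have $\nu_n=i$. By \eqref{eq:conv}, some entry of $-m\eps_n+\rho'-\nu$ is at most $-r-m$. This must be the last entry, and it forces $i=n-1$. So we may replace $\ext\fb'$ in \eqref{eq:Nm} by the ideal $\ext^{n-1}\fu\otimes\ext\fb_L$.

As in Lemma \ref{lem:DL}, the cohomology of $\ext\fb_L$ on $Q/B'$ is a trivial $Q$-module, equal to $H^*(B_L;\ext\fb_L)$. The character $\ext^{n-1}\fu\otimes m\eps_n$ gives the line bundle $\Omega^{n-1}(-m)$ on $G/Q=\mathbb P^{n-1}$. Its only cohomology is $H^0(\lambda)^\vee$, in degree $n-1$. Finally, $\Ext_G^*(H^0(\lambda),H^0(\lambda))=k$. So \eqref{eq:Nm} is free of rank one over $H^*(B_L;\ext\fb_L)$. Its generator has degree $3(n-1)$, with $n-1$ each from $U^\sharp$, from $\ext^{n-1}\fu$, and from $\mathbb P^{n-1}$.
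\end{proof}

\begin{cor}\label{cor:modp}
The groups $H^s(\Sn;\omega^j)$ are finite for all $s,j$. We have $H^*(\Sn;A)\cong\Lambda_n$. For $1\le m\le p-n$, the module $H^*(\Sn;\omega^{m(p-1)})$ is free over $\Lambda_{n-1}$ on two generators, of degrees $0$ and $1$.
\end{cor}
\begin{proof}
A class in $E_1(0)$ of weight less than $ip$ has degree less than $2i$. So $x_{2i-1}$, which has weight $ip$, is a permanent cycle. Hence $H^*(\Disp;\cO)\cong\Lambda_n$.

In both parts of Proposition \ref{prop:E1}, the generator $a$ spans the lowest weight, so it is a permanent cycle. In part (2), the only classes of lower weight than $\xi a$ are the multiples of $a$, which have the wrong degree to be hit. So $\xi a$ is a permanent cycle too, and the spectral sequences collapse.

Thus $H^*(\Disp;\chi_0)$ is free over $\Lambda_n$ on a class of degree $n-1$. Likewise $H^*(\Disp;\chi_{m(p-1)})$ is free over $\Lambda_{n-1}$ on classes of degrees $3n-3$ and $3n-2$. The algebra $\Lambda_i$ is self-dual with top degree $i^2$, so the claims follow from Proposition \ref{prop:dual}.
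\end{proof}

\subsection{Integral cohomology}
We need one standard fact to identify the generators. From here on, $v_h\in\omega^{p^h-1}/(v_1,\dots,v_{h-1})$ is the usual invariant class.

\begin{lem}\label{lem:H0}
For $0<j<p^2-1$, we have $H^0(\Sn;\omega^j/v_1)=0$.
\end{lem}
\begin{proof}
Put $A_h=A/(u_1,\dots,u_{h-1})$. By Corollary \ref{cor:modp} and long exact sequences, $H^0(\Sn;A_h)$ is finite. So it contains no nonzero element of the maximal ideal, since the powers of such an element are distinct.

If $h<n$ and $i<0$, it follows that $A_h\otimes\omega^i$ has no nonzero invariant $f$. Otherwise $f^{p^h-1}v_h^{-i}$ would be such an element. Hence, for $2\le h<n$, a nonzero invariant of $A_h\otimes\omega^j$ is not divisible by $v_h$. By induction, a nonzero invariant of $\omega^j/v_1$ stays nonzero modulo $\fm$. But $k^\times\subset\Sn$ acts nontrivially on $\omega^j/\fm$.
\end{proof}

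\begin{mainthm}\label{thm:coh}
Let $2\le n\le p-2$.
\begin{enumerate}
\item The map $H^*(\Gn;\WW)\to H^*(\Gn;\pi_0E_n)$ is an isomorphism. These groups and $H^*(\Gn;\Z_p)$ are torsion-free.
\item For $1\le m\le p-n$, we have $H^*(\Gn;\pi_{2m(p-1)}E_n)=\alpha_m\cdot H^*(\Gn;\Z_p)$. This is an $\F_p$-vector space with Poincar\'e series $\mathsf t\prod_{i=1}^{n-1}(1+\mathsf t^{2i-1})$.
\end{enumerate}
\end{mainthm}
\begin{proof}
(1) The residue map gives a retraction of algebras $H^*(\Sn;A)\to H^*(\Sn;k)$. Since $H^{n^2}(\Sn;k)\ne0$, its kernel does not contain the socle of $\Lambda_n$. So the kernel is zero, and $k\to A$ induces an isomorphism. By $p$-completeness, so does $\WW\to\pi_0E_n$. Now take Galois invariants.

By Lazard, $H^*(\Sn;\mathbb Q_p)$ is the Lie algebra cohomology of a form of $\mathfrak{gl}_n$, of dimension $2^n$. This equals $\dim\Lambda_n$, so $H^*(\Sn;\Z_p)$ is torsion-free. The Galois group acts by conjugation in the division algebra, which is trivial on Lie algebra cohomology. As $p\nmid n$, we get $H^*(\Gn;\Z_p)=H^*(\Sn;\Z_p)$.

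(2) Put $M=\pi_{2m(p-1)}E_n$. By Galois descent, $H^*(\Sn;M)=H^*(\Gn;M)\otimes\WW$, so we may work with $\Sn$. The central element $1+p$ acts on $M$ by a scalar that is $1$ modulo $p$ but not modulo $p^2$. So $p$ kills $H^*(\Sn;M)$, and there are exact sequences
\[
0\to H^s(\Sn;M)\to H^s(\Sn;M/p)\to H^{s+1}(\Sn;M)\to0 .
\]
Corollary \ref{cor:modp} now gives the Poincar\'e series.

Modulo $\fm$, the reduction $\bar\alpha_1$ is the nonzero class $h_{1,0}$ \cite[\S6.3]{Ra}, whereas $x_1v_1$ becomes zero. So $\bar\alpha_1$ is not a multiple of $x_1v_1$. By Lemma \ref{lem:H0}, multiplication by $v_1^{m-1}$ is injective on $H^1(\Sn;\omega^{p-1})$. Thus $\bar\alpha_m=mv_1^{m-1}\bar\alpha_1$ is not a multiple of $x_1v_1^m$.

It follows that $v_1^m$ and $\bar\alpha_m$ form a $\Lambda_{n-1}$-basis of $H^*(\Sn;M/p)$. By (1), all classes in $\Lambda_{n-1}$ lift to $H^*(\Sn;\WW)$. Comparing dimensions, we find that the multiples of $\alpha_m$ exhaust $H^*(\Sn;M)$.
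\end{proof}

\section{Profinite descent and exotic Picard groups}\label{sec:pic}

In this section, we apply Main Theorem \ref{thm:coh} to the descent spectral sequence
\begin{equation}\label{eq:dss}
E_2^{s,t}=H^s(\Gn;\pi_t\pic(E_n))\Longrightarrow\pi_{t-s}\pic_{K(n)}(S^0_{K(n)}),\qquad t-s\ge0,
\end{equation}
of \cite{LZ,Mor}. We regard it as the spectral sequence of the cosimplicial Picard spectrum of $E_n^{\wedge(\bullet+1)}$, with $K(n)$-local smash products. We use three facts about it.
\begin{itemize}
\item The group $\kappa_n$ is the part of $\pi_0$ in filtration $\ge2$; see \cite[Theorem 4.4]{Mor} and \cite[\S3.4]{LZ}.
\item For $t\ge2$, $E_2^{s,t}=H^s(\Gn;\pi_{t-1}E_n)$. This vanishes unless $s\le n^2$ and $t=2m(p-1)+1$ for some $m\ge1$.
\item The group $E_2^{0,1}=\Z_p^\times$ consists of permanent cycles, as these are units of the sphere.
\end{itemize}

\begin{prop}\label{prop:J}
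For $1\le m\le p-n$, the whole row $E_2^{*,2m(p-1)+1}$ of \eqref{eq:dss} consists of permanent cycles.
\end{prop}
\begin{proof}
Put $t=2m(p-1)$. For a connective spectrum $X$ of finite type, let $C^\bullet(X)$ be the levelwise $p$-completion of $\operatorname{colim}_H\map((\Gn/H)^{\bullet},X)$. Here $H$ runs over the open normal subgroups, and $\Gn$ acts trivially on $X$. The associated spectral sequence has $E_2$-page $H^s(\Gn;\pi_*X\otimes\Z_p)$.

Let $P^\bullet=\tau_{\ge2}\pic(E_n^{\wedge(\bullet+1)})$, which is levelwise $p$-complete. The Galois extensions $E_n^{hH}$ give compatible maps of cosimplicial rings
\[
\map((\Gn/H)^\bullet,S^0)\to\map((\Gn/H)^\bullet,E_n^{hH})\to E_n^{\wedge(\bullet+1)}.
\]
Since $\pic$ preserves finite products, we obtain $C^\bullet(\tau_{\ge2}\pic(S^0))\to P^\bullet$. Precompose with the $J$-homomorphism on $X=\tau_{\ge t}ku$. As $\pi_tP^\bullet=0$, the result is a map
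\[
C^\bullet(X)\longrightarrow\tau_{\ge t+1}P^\bullet .
\]

Multiples of the Chern character map $X$ to a product of Eilenberg--MacLane spectra. This map is injective on $E_2$-pages, because $H^*(\Gn;\Z_p)$ is torsion-free. So the spectral sequence of $C^\bullet(X)$ collapses, and every $x\in H^s(\Gn;\Z_p)$ lifts to $\pi_{t-s}\Tot C^\bullet(X)$. The image of this lift in $\pi_{t-s}\Tot\tau_{\ge t+1}P^\bullet$ projects to a permanent cycle
\[
j(x)\in H^{s+1}(\Gn;\pi_tE_n)=E_2^{s+1,t+1}.
\]

To identify $j(x)$, we may truncate above degree $t+1$. In that range $X$ agrees $p$-adically with $S^t$, and the $J$-homomorphism is given by a generator $y\in\pi_{t-1}S^0$ of the image of $J$. By \cite[\S5.2]{MS}, there is a natural equivalence $\tau_{[t,t+1]}\pic(R)\simeq\Sigma\tau_{[t-1,t]}R$. So $j$ is induced by the map $y\colon C^\bullet(S^{t-1})\to E_n^{\wedge(\bullet+1)}$.

Thus $j$ is, up to sign, the connecting homomorphism of
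\[
0\to\pi_tE_n\to\pi_t(E_n\wedge Cy)\to\pi_0E_n\to0,
\]
restricted to $\Z_p\subset\pi_0E_n$. The class of this extension is the $e$-invariant of $y$, which is a unit multiple of $\alpha_m$ \cite[\S5.3]{Ra}. So $j(x)$ is a unit multiple of $\alpha_mx$. By Main Theorem \ref{thm:coh}, these classes fill the row.
\end{proof}

\begin{mainthm}\label{thm:pic}
Let $2\le n\le p-2$, and let $N_m$ be the number of subsets of $\{1,3,\dots,2n-3\}$ with sum $2m(p-1)$.
\begin{enumerate}
\item $\kappa_n=0$ if and only if $(n-1)^2<2p-2$.
\item $\kappa_n$ surjects onto $(\Z/p)^{N_1}$.
\item If $n^2\le2(p-1)(p-n+1)$, then $\kappa_n$ has a finite filtration with quotients $(\Z/p)^{N_m}$ for $m\ge1$. In particular, it has order $p^{N_1+N_2+\cdots}$.
\end{enumerate}
\end{mainthm}
\begin{proof}
The terms of \eqref{eq:dss} that contribute to $\kappa_n$ are the $E_2^{s,s}$ with $s=2m(p-1)+1\le n^2$. Suppose that $m\le p-n$. By Main Theorem \ref{thm:coh}, this term is $(\Z/p)^{N_m}$. By Proposition \ref{prop:J}, it consists of permanent cycles. A differential into it would start at $E^{0,1}$ or in a row with smaller $m$, so it is zero. Hence the term survives to $E_\infty$.

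Taking $m=1$ proves (2). The hypothesis of (3) says that every contributing $m$ satisfies $m\le p-n$, so (3) follows as well.

If $(n-1)^2<2p-2$, then $n^2<4p-3$, so only $m=1$ can contribute. Also $N_1=0$, because $1+3+\dots+(2n-3)=(n-1)^2$. So $\kappa_n=0$.

Conversely, induction on $i$ shows that the subset sums of $\{1,3,\dots,2i-1\}$ are all the integers in $[0,i^2]$ other than $2$ and $i^2-2$. For odd $p$, the number $2p-2$ is neither $2$ nor $(n-1)^2-2$. So $2p-2\le(n-1)^2$ implies $N_1>0$, and then $\kappa_n\ne0$ by (2).
\end{proof}

\begin{cor}
If $n\ge3$ and $(n-1)^2<2p-2$, then $\Pic_{K(n)}\cong\Z_p\oplus\Z_p\oplus\Z/(2p^n-2)$.
\end{cor}
\begin{proof}
The hypotheses imply $n\le p-2$, so $\kappa_n=0$. By \cite[Theorem A]{BSSW}, the quotient $\Pic_{K(n)}/\kappa_n$ is the stated group at every odd prime.
\end{proof}

The condition $p\ge n+2$ enters through \eqref{eq:D}, and it is also the range in which Lazard's theory applies to the Sylow pro-$p$ subgroup of $\Sn$. At odd primes, $\kappa_{p-1}\neq0$ by \cite{GHMR,BGHS}. We do not settle the larger heights.

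\begin{quest}\label{q}
Is $\kappa_n\ne0$ for every odd prime $p$ and every $n\ge p$? Does the formula for the order of $\kappa_n$ hold for all $n\le p-2$?
\end{quest}

\begin{thebibliography}{99}
\bibitem{BMR} T. Barthel, L. Mann, R. Ray, T. M. Schlank, A. Senger, J. Weinstein, X. Zhou, \emph{On the chromatic splitting conjecture in coheight 1}, arXiv:2611.27879.
\bibitem{BSSW} T. Barthel, T. M. Schlank, N. Stapleton, J. Weinstein, \emph{On Hopkins' Picard group}, arXiv:2407.20958.
\bibitem{BBGHPS} A. Beaudry, I. Bobkova, P. Goerss, H.-W. Henn, V.-C. Pham, V. Stojanoska, \emph{The exotic $K(2)$-local Picard group at the prime 2}, arXiv:2212.07858.
\bibitem{BGH} A. Beaudry, P. Goerss, H.-W. Henn, \emph{Chromatic splitting for the $K(2)$-local sphere at $p=2$}, Geom. Topol. 26 (2022).
\bibitem{BGHS} A. Beaudry, P. Goerss, M. Hopkins, V. Stojanoska, \emph{Dualizing spheres for compact $p$-adic analytic groups and duality in chromatic homotopy}, Invent. Math. 229 (2022).
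\bibitem{BNP} C. Bendel, D. Nakano, C. Pillen, \emph{On the vanishing ranges for the cohomology of finite groups of Lie type}, Int. Math. Res. Not. (2012).
\bibitem{CZ} D. Culver, N. Zhang, \emph{Exotic Picard groups and chromatic vanishing via the Gross--Hopkins duality}, arXiv:2203.09455.
\bibitem{DL} A. Dotto, B. V. Le Hung, \emph{Cohomology of $p$-adic Chevalley groups}, arXiv:2507.13500.
\bibitem{GHMR} P. Goerss, H.-W. Henn, M. Mahowald, C. Rezk, \emph{On Hopkins' Picard groups for the prime 3 and chromatic level 2}, J. Topol. 8 (2015).
\bibitem{HMS} M. Hopkins, M. Mahowald, H. Sadofsky, \emph{Constructions of elements in Picard groups}, Contemp. Math. 158 (1994).
\bibitem{Ho} M. Hovey, \emph{Morita theory for Hopf algebroids and presheaves of groupoids}, Amer. J. Math. 124 (2002).
\bibitem{Ja} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.
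\bibitem{KS} M. B. Kang, A. Salch, \emph{The mod $p$ cohomology of the Morava stabilizer group at large primes}, arXiv:2410.24171.
\bibitem{Ke} G. Kempf, \emph{The Grothendieck--Cousin complex of an induced representation}, Adv. Math. 29 (1978).
\bibitem{Lau} E. Lau, \emph{Displays and formal $p$-divisible groups}, Invent. Math. 171 (2008).
\bibitem{Laz} M. Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).
\bibitem{LZ} G. Li, N. Zhang, \emph{The inverse limit topology and profinite descent on Picard groups in $K(n)$-local homotopy theory}, arXiv:2309.05039.
\bibitem{MS} A. Mathew, V. Stojanoska, \emph{The Picard group of topological modular forms via descent theory}, Geom. Topol. 20 (2016).
\bibitem{Mor} I. Mor, \emph{Picard and Brauer groups of $K(n)$-local spectra via profinite Galois descent}, arXiv:2306.05393.
\bibitem{OA} OpenAI, \emph{Finite generation for the $K(n)$-local sphere}, preprint (2026), github.com/openai/math.
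\bibitem{Ra} D. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, 2nd ed., Amer. Math. Soc., 2004.
\bibitem{Zi} T. Zink, \emph{The display of a formal $p$-divisible group}, Ast\'erisque 278 (2002).
\end{thebibliography}
\end{document}
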